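\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{cl}[thm]{COROLLARY}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{REMARKS}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Entanglement entropy of the Laughlin states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Entanglement entropy, area law, fractional quantum Hall effect}

\begin{abstract}
We prove that the Laughlin states of the fractional quantum Hall effect obey a strict area law. For every filling factor $1/m$ and every R\'enyi index $\alpha\in(0,\infty]$, the entanglement entropy of a bounded planar Jordan domain with perimeter at least one is at most a constant times this perimeter. The constant is independent of the number of particles, of the position of the domain relative to the edge of the droplet, and of any inserted quasi-holes. For large piecewise smooth domains inside the Laughlin droplet we prove a lower bound of the same order. To our knowledge, this was known only in the non-interacting case $m=1$. We assume neither a spectral gap nor screening in the associated plasma. The existence of the leading coefficient remains open.
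\end{abstract}

\maketitle
\tableofcontents

\section{Motivation}

A many-particle ground state obeys a strict area law if the entanglement entropy (EE) of a large region $\Lambda$ is of the order of the size of its boundary. For free fermions the EE is determined by the localized Fermi projection, and much is known; see \cite{PSh} for a recent survey. Interaction destroys this reduction. Proofs are then scarce, above all in the continuum and in more than one dimension.

Quantum Hall systems display this contrast clearly. The area law for a filled Landau level was computed by Rodr\'iguez and Sierra \cite{RS}. It was proved, with its coefficient, by Charles and Estienne \cite{CE} and by Leschke, Sobolev and Spitzer \cite{LSS}. Recently, Pfeiffer and Spitzer \cite{PS} showed that an area-law bound survives a hard wall, even though the wall carries gapless edge states. All these theorems concern free fermions.

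The fractional quantum Hall effect at filling factor $1/m$ is described by Laughlin's wave function \cite{L}. For $m\ge2$ it is strongly correlated, and it is the basic example of topological order. In the liquid regime its von Neumann EE is expected to be
\begin{equation}\label{KP}
a_m|\partial\Lambda|-\tfrac12\ln m+o(1)
\end{equation}
for large smooth discs $\Lambda$, see \cite{KP,LW}. The area law in \eqref{KP} is the premise of a large literature. It has been tested numerically for orbital cuts \cite{HZS} and real-space cuts \cite{SCRBB}. It has been derived from conformal field theory under a generalized screening hypothesis \cite{DRR}, and it governs the cost of matrix product representations \cite{ZM}. We know of no proof, for any $m\ge2$, that the EE of the planar Laughlin state is $O(|\partial\Lambda|)$.

The general area-law theorems do not settle this. They cover gapped chains \cite{H}, locally gapped frustration-free systems in two dimensions \cite{AAG} and, in a recent preprint \cite{OAI}, unique gapped ground states on the square lattice. They require finite-range interactions and a bounded local dimension. The Laughlin droplet lives in the continuum and has a gapless edge. Rigorous work on the Laughlin state itself has dealt with other questions, such as thin cylinders \cite{JLS}, truncated parent Hamiltonians \cite{NWY} and incompressibility \cite{LRY}.

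In this paper we prove matching upper and lower area-law bounds for all $m$ and all R\'enyi indices. The upper bound uses the scheme of \cite{PS}, which we carry over from a one-particle Fermi projection to the many-particle wave function.

\medskip
\textbf{Notation:} We identify the plane with $\C$ and write $D(z,r)$ for the open disc. The area of a set $A$ is $|A|$, the length of a boundary curve is $|\partial\Lambda|$, and $\#$ denotes cardinality. The letters $C$ and $c$ stand for positive constants that may change between lines. They never depend on the particle number or on the region.

For a compact operator $A$, let $\|A\|_p=(\tr(A^*A)^{p/2})^{1/p}$. For an integral operator, $\|A\|_2$ is the $\mathsf L^2$-norm of the kernel. We use the standard inequalities (see \cite{McC})
\begin{align}
\Big\|\sum\nolimits_\nu A_\nu\Big\|_p^p&\le\sum\nolimits_\nu\|A_\nu\|_p^p\,,&&0<p\le1\,,\label{triangle}\\
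\|A\|_p&\le\|A\|_q^\theta\,\|A\|_2^{1-\theta}\,,&&\tfrac1p=\tfrac\theta q+\tfrac{1-\theta}2\,,\quad\theta\in(0,1)\,.\label{holder}
\end{align}
We write $E\cdot A$ for the pointwise product of two kernels. If $E(X,Y)=\sum_\nu\phi_\nu(X)\chi_\nu(Y)$, then $E\cdot A=\sum_\nu\phi_\nu A\chi_\nu$, so \eqref{triangle} gives
\begin{equation}\label{schur}
\|E\cdot A\|_q^q\le\|A\|_q^q\sum\nolimits_\nu\big(\sup|\phi_\nu|\,\sup|\chi_\nu|\big)^q\,,\qquad0<q\le1\,.
\end{equation}

\section{Introduction}

Let $m,N\ge1$ be integers and let $f\ne0$ be a polynomial. We consider the normalized wave function
\begin{equation}\label{laughlin}
\Psi(z_1,\dots,z_N):=\mathcal Z^{-1/2}\prod_{j}f(z_j)\,\e^{-|z_j|^2/2}\prod_{i<j}(z_i-z_j)^m
\end{equation}
in $\mathsf L^2(\C^N)$. It describes fermions for odd $m$ and bosons for even $m$. The Laughlin state is the case $f=1$. Its particles fill the droplet $\mathbb D_N:=D(0,\sqrt{mN})$. The zeros of a general $f$ are quasi-holes. We write $\PP$ and $\E$ for the law with density $|\Psi|^2$ of the configuration $Z=(z_1,\dots,z_N)$.

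Let $\Lambda\subset\C$ be a Borel set. Put $\cX:=\bigsqcup_{n\ge0}\Lambda^n$ and $\cY:=\bigsqcup_{n\ge0}(\C\setminus\Lambda)^n$, with Lebesgue measure on each component and unit mass for $n=0$. Let $T:\mathsf L^2(\cY)\to\mathsf L^2(\cX)$ have the kernel
\begin{equation}\label{defT}
T(X,Y):=\binom N{\#X}^{1/2}\Psi(X,Y)\quad\text{if }\#X+\#Y=N\,,
\end{equation}
and $T(X,Y):=0$ otherwise. Fock space is the tensor product of the Fock spaces over $\Lambda$ and its complement, and $TT^*$ is the density matrix of $\Psi$ reduced to $\Lambda$. Up to ordering, $|T|^2$ is the probability density of $(X,Y)=(Z\cap\Lambda,Z\setminus\Lambda)$ under $\PP$. The $\alpha$-R\'enyi entanglement entropy is
\begin{equation}\label{defS}
S_\alpha(\Lambda):=\frac1{1-\alpha}\ln\tr(TT^*)^\alpha=\frac1{1-\alpha}\ln\|T\|_{2\alpha}^{2\alpha}\,.
\end{equation}
The cases $\alpha=1$ (von Neumann) and $\alpha=\infty$ are defined as limits. The function $\alpha\mapsto S_\alpha(\Lambda)$ is non-increasing.

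We say that $\Lambda$ \emph{bisects} a disc if exactly half of the area of the disc lies in $\Lambda$.

\begin{thm}\label{main}
Let $m\ge1$ and $\alpha\in(0,\infty]$. There are constants $C=C(m,\alpha)$, $c=c(m)>0$ and $\varepsilon=\varepsilon(m)\in(0,\frac18]$ such that the following holds for every $N\ge1$.
\begin{enumerate}
\item[(a)] Let $f\neq0$ be any polynomial. If $\Lambda$ is a bounded Borel set whose boundary is contained in a curve of length at most $\cL$, where $\cL\ge1$, then
\[S_\alpha(\Lambda)\le C\cL\,.\]
\item[(b)] Let $f=1$. If a Borel set $\Lambda$ bisects $n$ disjoint discs of radius $\varepsilon$ contained in $\mathbb D_N$, then
\[S_\alpha(\Lambda)\ge cn\,.\]
\end{enumerate}
\end{thm}

\begin{cl}\label{cor}
Let $f=1$. There are constants $c=c(m)>0$ and $C=C(m,\alpha)$ with the following properties.
\begin{enumerate}
\item[(a)] Let $\Lambda$ be bounded by a piecewise $\mathsf C^1$-smooth Jordan curve. If $L\ge L_0(\Lambda,m)$ and $L\Lambda\subset D(0,\sqrt{mN}-1)$, then
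\[cL|\partial\Lambda|\le S_\alpha(L\Lambda)\le CL|\partial\Lambda|\,.\]
\item[(b)] For the half-plane $\Lambda=\{\re z>0\}$ we have $c\sqrt N\le S_\alpha(\Lambda)\le C\sqrt N$.
\end{enumerate}
\end{cl}

\begin{remarks}
\begin{enumerate}
\item[(i)] In Theorem \ref{main}(a) the region may cross the edge of the droplet. If $\partial\Lambda$ consists of finitely many rectifiable curves, we may join them into one and obtain $S_\alpha(L\Lambda)=O(L)$ uniformly in $N$.
\item[(ii)] Both bounds pass to every trace-norm limit of $TT^*$ as $N\to\infty$. Indeed, $S_\alpha$ is lower semicontinuous for $\alpha<1$, and $S_\infty$ is continuous.
\item[(iii)] Small values of $\alpha$ control truncation errors. By (a), for every $k>0$ the eigenvalues of $TT^*$ beyond the $d$ largest sum to at most $\e^{C_k\cL}d^{-k}$.
\item[(iv)] We determine the order of the EE, but not the two constants in \eqref{KP}. For $m=1$ the leading coefficient is known \cite{CE,LSS}.
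\end{enumerate}
\end{remarks}

The upper bound is organized as in \cite[Section 6]{PS}. There, a difference of two Fermi projections is cut into pieces localized on unit squares. All pieces obey the same a priori bound in every Schatten quasi-norm, while their Hilbert--Schmidt norms decay. Then \eqref{holder} transfers the decay to the quasi-norm, and \eqref{triangle} sums the pieces.

We cut $T$ into pieces $T_{ab}$ localized on \emph{cells} in configuration space. A cell is specified by coarse values of the multipole moments of the particles in dyadic squares along $\partial\Lambda$. This choice comes from the fast multipole method of Greengard and Rokhlin \cite{GR} and is made in Section \ref{sec:cells}. In Section \ref{sec:local} we prove
\begin{equation}\label{overview}
\sum_{a,b}\|T_{ab}\|_2^{2\beta}\le\e^{C\cL}\qquad\text{and}\qquad\sup_{a,b}\|T_{ab}\|_q\le\e^{C\cL}
\end{equation}
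for all $\beta\in(0,1)$ and $q\in(0,1]$. Interpolation then yields $\|T\|_p^p\le\e^{C\cL}$.

For the lower bound we write $\tr(TT^*)^2$ as an overlap between two copies of the state and the same two copies with their parts in $\Lambda$ exchanged, as in \cite{HGKM}. The exchange creates many close pairs of particles, which the Laughlin state suppresses. Both bounds rely on the correlation estimates of the next section.

\section{Estimates on correlation functions}\label{sec:corr}

We call a symmetric Borel function $G:\C^N\to(0,\infty)$ \emph{tame} if $G(Z)\le\e\,G(Z')$ whenever $Z$ and $Z'$ differ in one coordinate. We normalize it by $\int G|\Psi|^2=1$. Let $\PP_G$ and $\E_G$ refer to the density $G|\Psi|^2$, and let
\[
\rho_k^G(z_1,\dots,z_k):=\frac{N!}{(N-k)!}\int\dd z_{k+1}\cdots\dd z_N\,G(Z)|\Psi(Z)|^2
\]
be its correlation functions. We set $\rho_k^G:=0$ for $k>N$ and omit the superscript if $G=1$.

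Microscopic density and separation bounds for Coulomb gases are known, see \cite{A,AR,T}. We need them uniformly in $k$, $f$ and $G$, so we give proofs. The use of random Lagrange polynomials is borrowed from \cite{A,AR}.

\begin{prop}\label{upper corr}
There is a universal constant $K$ such that, for all $m,N,f,k$ and all tame $G$,
\[
\rho_k^G\le K^k\,,\qquad\text{and}\qquad\rho_2^G(z,w)\le32\e\pi K^2|z-w|^2\quad\text{if }|z-w|\le\tfrac14\,.
\]
\end{prop}

\begin{proof}
Let $\Phi\ne0$ be a polynomial in $n$ variables times $\prod_j\e^{-|z_j|^2/2}$. Assume that $|\Phi|$ is symmetric and that $\Phi$ vanishes when two variables coincide. Let $G$ be tame on $\C^n$ and let $\rho$ be the one-point function of the law proportional to $G|\Phi|^2$. We claim that $\bar\rho:=\sup\rho\le K$. Note that $\bar\rho<\infty$, because $G$ is bounded.

Put $s:=1/100$ and write $\rho=\rho_{\rm iso}+\rho_{\rm cl}$. Here $\rho_{\rm cl}(z)$ is the contribution of the configurations having another particle within distance $s$ of $z$. We apply Lemma \ref{mean value} in the first variable, once without zeros and once with one zero. Using tameness and integrating over the other variables, we get
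\[
\rho(z)\le2\e\int_{D(z,1)}\rho\,,\qquad\rho_{\rm cl}(z)\le2\e(4s)^2\int_{D(z,1)}\rho\le32\e\pi s^2\bar\rho\,.
\]
A unit disc contains at most $(1+2/s)^2$ points with mutual distances larger than $s$. This bounds the integral of $\rho_{\rm iso}$ over any unit disc. Hence
\[
\bar\rho\le2\e(1+2/s)^2+64\e^2\pi^2s^2\bar\rho\le2\e\cdot201^2+\tfrac12\bar\rho\,,
\]
and the claim holds with $K:=4\e\cdot201^2$.

Now freeze $z_1,\dots,z_{k-1}$ in $\Psi$ and $G$. Either the resulting function $\Phi$ vanishes identically, or the claim applies to it. In both cases $\rho_k^G\le K\rho_{k-1}^G$, which proves the first bound. Lemma \ref{mean value} with the zero $w$ gives
\[
\rho_2^G(z,w)\le2\e(4|z-w|)^2\int_{D(z,1)}\dd z'\,\rho_2^G(z',w)\,,
\]
which proves the second.
\end{proof}

\begin{cl}\label{exp moment}
For every Borel function $\phi\ge0$ we have $\E\exp\sum_j\phi(z_j)\le\exp\big(K\int(\e^\phi-1)\big)$.
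\end{cl}

\begin{proof}
With $g:=\e^\phi-1$, the left-hand side is $\E\prod_j(1+g(z_j))=\sum_k\frac1{k!}\int\rho_k\,g^{\otimes k}$.
\end{proof}

\begin{prop}\label{lower corr}
Let $f=1$. There is $\kappa=\kappa(m)>0$ such that $\rho_1^G\ge\kappa$ on $\mathbb D_N$ for all $N$ and all tame $G$.
\end{prop}

\begin{proof}
Fix $z\in\mathbb D_N$. For a configuration of distinct points let
\[
\lambda_j:=\e^{-(|z|^2-|z_j|^2)/(2m)}\prod_{i\ne j}\frac{z-z_i}{z_j-z_i}\,.
\]
Then $|\lambda_j|^{2m}=|\Psi(Z^{j\to z})/\Psi(Z)|^2$, where $Z^{j\to z}$ is $Z$ with $z_j$ replaced by $z$. Take the function $g$ from Lemma \ref{peak} and put $I:=\int|g|$. Lagrange interpolation gives $g(z)=\sum_jg(z_j)\lambda_j$. By H\"older's inequality,
\[
|g(z)|\le\Big(\E_G\sum_j|g(z_j)|\Big)^{1-\frac1{2m}}\Big(\E_G\sum_j|g(z_j)|\,|\lambda_j|^{2m}\Big)^{\frac1{2m}}\,.
\]
The first expectation is at most $KI$. The second equals
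\[
N\int\dd Z\,|g(z_1)|\,G(Z)\,|\Psi(z,z_2,\dots,z_N)|^2\le\e\,I\,\rho_1^G(z)\,.
\]
Thus $\rho_1^G(z)\ge\e^{-1}K^{1-2m}(|g(z)|/I)^{2m}$, and Lemma \ref{peak} bounds this from below.
\end{proof}

\section{Dyadic squares, multipole moments, and cells}\label{sec:cells}

In this section and the next, $\Lambda\ne\emptyset$ and $\cL$ are as in Theorem \ref{main}(a). We fix $q\in(0,1]$ and put
\[\delta:=2^{-1/q}/12\,.\]
Constants may depend on $m$ and $q$, but not on $f$.

Choose $c_*\in\Lambda$ and an integer $J$ such that $\ell_*:=2^J\delta\in[32\cL,64\cL)$. Let $r:=\ell_*/32$. Since $\operatorname{diam}\Lambda\le\operatorname{diam}\partial\Lambda\le\cL$, the set $\Lambda$ lies in $\overline{D(c_*,r)}$. Let $Q_*$ be the half-open square with centre $c_*$ and side $\ell_*$. We subdivide it dyadically into half-open squares $Q$ with centres $c_Q$ and sides $\ell_Q\in\{\delta,2\delta,\dots,\ell_*\}$.

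Two squares of equal size are \emph{neighbours} if their closures meet; in particular, every square is its own neighbour. They form a \emph{separated pair} if they are not neighbours but their parents are. Each square has at most $36$ separated partners. The parents of neighbours are neighbours. Therefore every $(x,y)\in\Lambda\times(\C\setminus\Lambda)$ falls into exactly one of three classes:
\begin{itemize}
\item \emph{near}: $x$ and $y$ lie in neighbouring squares of side $\delta$;
\item \emph{intermediate}: $(x,y)\in Q\times Q'$ for a separated pair $(Q,Q')$, which is then unique;
\item \emph{far}: $y\notin Q_*$.
\end{itemize}

Let $\cQ$ be the family of squares with $\operatorname{dist}(Q,\partial\Lambda)\le6\ell_Q$. It contains $Q_*$. In the first two classes, $|x-y|$ is less than six times the side of the two squares, and the segment from $x$ to $y$ meets $\partial\Lambda$. So both squares belong to $\cQ$. Cutting the curve that contains $\partial\Lambda$ into arcs of length at most $\ell$, we see that $\cQ$ has at most $C\cL/\ell$ squares of side $\ell$. Summing over the dyadic values of $\ell$ gives
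\begin{equation}\label{count}
\#\cQ\le C\sum_{Q\in\cQ}\ln^2(2+\ell_Q)\le C\cL\,.
\end{equation}

For $Q\in\cQ$, $X\in\cX$ and $k\ge0$ define the multipole moments and the size
\[
M_{Q,k}(X):=\sum_{x\in X\cap Q}\Big(\frac{x-c_Q}{\ell_Q}\Big)^k\,,\qquad n_Q(X):=\#(X\cap Q)\,.
\]
Define $M'_{Q,k}(Y)$ and $n'_Q(Y)$ for $Y\in\cY$ in the same way.

The far pairs need one further index, which we call $\infty$. For $|z-c_*|<16r$ let
\begin{equation}\label{defH}
H_Y(z):=-\overline{c_*}(z-c_*)+\sum_w\ln\Big(1-\frac{z-c_*}{w-c_*}\Big)=:\sum_{k\ge1}M'_{\infty,k}(Y)\Big(\frac{z-c_*}{2r}\Big)^k\,.
\end{equation}
Here $w$ runs, with multiplicity, through those zeros of $f(z)\prod_{y\in Y}(z-y)^m$ that lie outside $Q_*$. We also set
\[
M_{\infty,k}(X):=\sum_{x\in X}\Big(\frac{x-c_*}{2r}\Big)^k\,,\quad n_\infty(X):=\#X\,,\quad n'_\infty(Y):=\Big\lceil\sup_{k\ge1}2^{k/2}|M'_{\infty,k}(Y)|\Big\rceil\,.
\]
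The supremum is finite because $H_Y$ is holomorphic in $D(c_*,16r)$. For all $i\in\mathcal I:=\cQ\cup\{\infty\}$ and $k\ge1$ we now have
\begin{equation}\label{size}
|M_{i,k}|\le2^{-k/2}n_i\,,\qquad|M'_{i,k}|\le2^{-k/2}n'_i\,.
\end{equation}

For $w\in\C$, let $[w]$ be obtained by rounding the real and imaginary parts of $w$ towards zero. The \emph{label} of $X$ is the collection of integers and Gaussian integers
\[
n_i(X)\,,\quad\big[2^{k/4}M_{i,k}(X)\big]\,,\qquad i\in\mathcal I\,,\ k\ge1\,.
\]
The label of $Y$ is defined likewise with the primed quantities. Let $\cX_a$ and $\cY_b$ be the sets of configurations with labels $a$ and $b$. We call $\cX_a\times\cY_b$ a \emph{cell} and put $T_{ab}:=1_{\cX_a}T1_{\cY_b}$.

By \eqref{size}, the entry $[2^{k/4}M_{i,k}]$ vanishes if $2^{k/4}>n_i$. Otherwise it takes at most $(2n_i+1)^2$ values. Hence the number of cells with prescribed sizes $(n_i,n_i')_{i\in\mathcal I}$ is at most $\e^{C_0\Omega}$, where $C_0$ is universal and
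\begin{equation}\label{Omega}
\Omega:=\sum_{i\in\mathcal I}\big(\ln^2(2+n_i)+\ln^2(2+n_i')\big)\,.
\end{equation}

The next lemma shows that on a cell the kernel is of rank one, up to the near pairs and a controlled multiplier. Let
\[
\Pi(X,Y):=\prod_{x\in X,\ y\in Y:\ (x,y)\text{ near}}\big(4(x-y)\big)^m\,.
\]

\begin{lemma}\label{factor}
On each cell we can write
\[
T(X,Y)=\Pi(X,Y)\,\exp\Big(\sum\nolimits_\iota\phi_\iota(X)\chi_\iota(Y)\Big)\,u(X)v(Y)\,,
\]
where the numbers $t_\iota:=\sup|\phi_\iota|\sup|\chi_\iota|$ satisfy $t_\iota\le2m$ and $\sum_\iota t_\iota^q\le C\cL$.
\end{lemma}

\begin{proof}
On a cell, $\#X$ and all the numbers $n_Q,n_Q'$ with $Q\in\cQ$ are constant. So $T$ is a function of $X$ times a function of $Y$ times $\prod_{x\in X,y\in Y}(x-y)^m$. The near pairs contribute a constant multiple of $\Pi$.

Consider a separated pair $(Q,Q')$ in $\cQ$ with side $\ell$. Write $x=c_Q+\ell\xi$, $y=c_{Q'}+\ell\eta$ and $d=(c_Q-c_{Q'})/\ell$. Then $|\xi|,|\eta|\le2^{-1/2}$ and $|d|\ge2$. Expanding $\ln(1+(\xi-\eta)/d)$ gives
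\[
x-y=\ell d\,\exp\sum_{k+l\ge1}\gamma_{kl}\xi^k\eta^l\,,\qquad|\gamma_{kl}|\le\binom{k+l}k2^{-k-l}\le1\,.
\]
The pairs in $Q\times Q'$ therefore contribute a constant times
\[\exp\Big(m\sum_{k+l\ge1}\gamma_{kl}M_{Q,k}(X)M'_{Q',l}(Y)\Big)\,.\]
The terms with $k=0$ or $l=0$ depend on only one of $X$ and $Y$.

By \eqref{defH}, the far pairs contribute
\[
\prod_{y\in Y\setminus Q_*}(c_*-y)^{m\#X}\;\prod_{x\in X}\e^{-H_\emptyset(x)}\;\exp\sum_{k\ge1}M_{\infty,k}(X)M'_{\infty,k}(Y)\,.
\]

For $k\ge1$ write $M_{i,k}=\hat M_{i,k}+\mu_{i,k}$ with $\hat M_{i,k}:=2^{-k/4}[2^{k/4}M_{i,k}]$, and similarly for $M'_{i,k}$. Then $\hat M_{i,k}$ is constant on the cell, $|\hat M_{i,k}|\le|M_{i,k}|$ and $|\mu_{i,k}|\le\sqrt2\,2^{-k/4}$. We insert
\[MM'=\hat MM'+M\hat M'-\hat M\hat M'+\mu\mu'\]
in the exponents above. All series converge absolutely by \eqref{size}. The first three terms are absorbed into $u$ and $v$. The remaining terms are $m\gamma_{kl}\mu_{Q,k}\mu'_{Q',l}$, with $t_\iota\le2m\,2^{-(k+l)/4}$, and $\mu_{\infty,k}\mu'_{\infty,k}$, with $t_\iota\le2\cdot2^{-k/2}$. By \eqref{count} there are at most $C\cL$ separated pairs in $\cQ$, which completes the proof.
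\end{proof}

The size $n'_\infty$ involves all distant particles. Our bounds are uniform in $N$ because a single particle in $\Lambda$ is enough to control it.

\begin{lemma}\label{far field}
We have $\E\big[1_{X\ne\emptyset}\exp\big(n'_\infty(Y)/(15\ell_*^2)\big)\big]\le C\ell_*^2$.
\end{lemma}

\begin{proof}
Let $D_*:=D(c_*,4\ell_*)$ and
\[
V:=\sum_{j:\,z_j\in\Lambda}\frac1{|D_*|}\int_{D_*}\dd z\,\frac{|\Psi(Z^{j\to z})|^2}{|\Psi(Z)|^2}\,,\qquad B:=\ln(1+V)+10\ell_*^2\,.
\]
Then $\E V=|\Lambda|\,|D_*|^{-1}\int_{D_*}\rho_1\le K\ell_*^2$. Since $\exp(B/\ell_*^2)\le\e^{10}(1+V)$, it suffices to prove $n'_\infty\le15B$ whenever $\Psi(Z)\neq0$ and some $x=z_j$ lies in $\Lambda$.

The entire function $F(z):=\e^{-\overline{c_*}(z-c_*)}f(z)\prod_{i\ne j}(z-z_i)^m$ satisfies
\[
\Big|\frac{F(z)}{F(x)}\Big|^2=\frac{|\Psi(Z^{j\to z})|^2}{|\Psi(Z)|^2}\,\e^{|z-c_*|^2-|x-c_*|^2}\,.
\]
The sub-mean value inequality on discs of radius $\ell_*$ gives $|F/F(x)|^2\le16\,\e^{16\ell_*^2}V$ on $D(c_*,3\ell_*)$. In particular, $\ln|F/F(x)|\le B$ on $\overline{D(x,2\ell_*)}$. By Jensen's formula, $F$ has at most $B/\ln2\le2B$ zeros in $D(x,\ell_*)\supset Q_*$.

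Let $w$ run through the zeros of $F$ in $Q_*$. For $z\in D(c_*,16r)$ we obtain
\[
\re\big(H_Y(z)-H_Y(x)\big)=\ln\Big|\frac{F(z)}{F(x)}\Big|+\sum_w\ln\frac{|x-w|}{|z-w|}\le B+\sum_w\ln\frac{\ell_*}{|z-w|}\,.
\]
The left-hand side is harmonic in $z$. The mean of $\ln(\ell_*/|\cdot-w|)$ over any disc of radius $4r=\ell_*/8$ is at most $\ln8+\frac12<3$. Averaging over such discs, we find $\re(H_Y-H_Y(x))\le7B$ on $\overline{D(x,10r)}$.

The Borel--Carath\'eodory inequality now yields $|H_Y-H_Y(x)|\le14B$ on $\overline{D(x,5r)}\supset\overline{D(c_*,4r)}$. By Cauchy's estimate, $|M'_{\infty,k}|\le14B\,2^{-k}$. Hence $n'_\infty\le14B+1\le15B$.
\end{proof}

\section{Local and global estimates on the Laughlin kernel}\label{sec:local}

Let $T_\emptyset$ be the part of $T$ with $X=\emptyset$. It has rank at most one, so $\|T_\emptyset\|_p\le1$ for all $p$. From now on, sums over $a,b$ run over the cells with $X\ne\emptyset$. We begin with the Hilbert--Schmidt estimate in \eqref{overview}.

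\begin{prop}\label{HS}
For every $\beta\in(0,1)$ there is $C=C(m,q,\beta)$ such that $\sum_{a,b}\|T_{ab}\|_2^{2\beta}\le\e^{C\cL}$.
\end{prop}

\begin{proof}
Labels do not depend on the order of the particles. So $P_{ab}:=\|T_{ab}\|_2^2$ is the $\PP$-probability that $(Z\cap\Lambda,Z\setminus\Lambda)$ lies in the cell. Choose $C_1$ so large that
\[\sum_{n\ge0}\exp\big(-(C_1-C_0)\ln^2(2+n)\big)\le1\,.\]
By the count preceding \eqref{Omega}, the weights $w_{ab}:=\e^{-C_1\Omega}$ satisfy $\sum w_{ab}\le1$. With $s:=(1-\beta)/\beta$, H\"older's inequality gives
\[
\sum_{a,b}P_{ab}^\beta=\sum_{a,b}\big(P_{ab}w_{ab}^{-s}\big)^\beta w_{ab}^{1-\beta}\le\Big(\E\big[1_{X\ne\emptyset}\,\e^{sC_1\Omega}\big]\Big)^\beta\,.
\]

For $A>0$ we have $2+n\le(2+A)(1+n/A)$. Since $\ln^2(1+x)\le x$ for $x\ge0$, it follows that
\begin{equation}\label{tangent}
\ln^2(2+n)\le2\ln^2(2+A)+2n/A\,.
\end{equation}
We use this with $A=\ell_Q^2$ for $n_Q$ and $n'_Q$, and note that $n_\infty=n_{Q_*}$. Together with \eqref{count}, this shows
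\[
\Omega\le C\cL+\sum_j\phi(z_j)+\ln^2(2+n'_\infty)\,,\qquad\phi:=4\sum_{Q\in\cQ}\ell_Q^{-2}1_Q\,.
\]
Here $\phi\le6\delta^{-2}$ and $\int\phi=4\#\cQ\le C\cL$. Put $t:=2sC_1$. Corollary \ref{exp moment} gives $\E\exp\big(t\sum_j\phi(z_j)\big)\le\e^{C\cL}$. Next, \eqref{tangent} with $A=30t\ell_*^2$ and Lemma \ref{far field} give
\[
\E\big[1_{X\ne\emptyset}\,\e^{t\ln^2(2+n'_\infty)}\big]\le C\ell_*^2\,\e^{C\ln^2(2+\ell_*)}\le\e^{C\cL}\,.
\]
The Cauchy--Schwarz inequality combines these two bounds into the claim.
\end{proof}

For the a priori estimate we first show that the near factors can be removed at a cost of boundary order.

\begin{lemma}\label{near}
The kernel $T/\Pi$ satisfies $\|T/\Pi\|_2^2\le\e^{C\cL}$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the part of $\Lambda$ covered by the squares of side $\delta$ in $\cQ$. Then $|\Sigma|\le C\cL$. Every near pair $(x,y)$ has $x\in\Sigma$ and $|x-y|\le3\delta\le\frac14$.

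Suppose that $x_1,\dots,x_k$ are the particles in $\Sigma$, and let $W$ denote all the others. Then $Y\subset W$. In each variable $x_i$, the function $\Psi$ is divisible by $\prod_{y\in Y}(x_i-y)^m$, whatever the values of the other $x_j$. We apply Lemma \ref{mean value} successively in $x_1,\dots,x_k$, each time with the zeros $y$ that are near $x_i$. This gives
\[
\frac{|\Psi(x_1,\dots,x_k,W)|^2}{|\Pi|^2}\le2^k\int_{D(x_1,1)\times\dots\times D(x_k,1)}\dd x'\,|\Psi(x'_1,\dots,x'_k,W)|^2\,.
\]
Multiply by $\binom Nk$, integrate $W$ over all of $\C^{N-k}$ and the $x_i$ over $\Sigma$, and sum over $k$. By Proposition \ref{upper corr},
\[
\|T/\Pi\|_2^2\le\sum_{k\ge0}\frac{(2\pi|\Sigma|)^k}{k!}\,\sup\rho_k\le\e^{2\pi K|\Sigma|}\,.\qedhere
\]
\end{proof}

\begin{prop}\label{apriori}
There is $C=C(m,q)$ such that $\|T_{ab}\|_q\le\e^{C\cL}$ for every cell.
\end{prop}

\begin{proof}
All kernels in this proof are restricted to the cell. By Lemma \ref{factor}, $T_{ab}=\Pi\cdot E\cdot R$ with $R(X,Y)=u(X)v(Y)$ and $E=\exp\sum_\iota\phi_\iota\chi_\iota$. Since $\sum_\iota t_\iota\le(2m)^{1-q}\sum_\iota t_\iota^q$, we have $|E|\ge\e^{-C\cL}$. As $R$ has rank at most one, Lemma \ref{near} implies
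\[
\|R\|_q=\|R\|_2\le\e^{C\cL}\|T/\Pi\|_2\le\e^{C\cL}\,.
\]

Next, we expand $E$ into the uniformly convergent series $\sum_\nu\prod_\iota(\phi_\iota\chi_\iota)^{\nu_\iota}/\nu_\iota!$ over finitely supported multi-indices $\nu$. By \eqref{schur} and $t_\iota\le2m$,
\[
\|E\cdot R\|_q^q\le\|R\|_q^q\prod_\iota\sum_{n\ge0}\Big(\frac{t_\iota^n}{n!}\Big)^q\le\|R\|_q^q\prod_\iota(1+Ct_\iota^q)\le\e^{C\cL}\,.
\]

It remains to multiply by $\Pi$. For each $Q\in\cQ$ of side $\delta$, the points of $X\cap Q$ are constant in number on the cell. Listed in their order of appearance in $X$, they are measurable functions $x_{Q,1},x_{Q,2},\dots$ of $X$. The same holds for $Y$. So $\Pi$ is a product of a fixed number of factors
\[
4\big(x_{Q,i}(X)-c_Q\big)-4\big(y_{Q',j}(Y)-c_Q\big)\,,
\]
where $Q$ and $Q'$ are neighbours. Both terms are at most $12\delta$ in modulus. By \eqref{schur}, multiplying a kernel by such a factor changes $\|\cdot\|_q^q$ by at most the factor $2(12\delta)^q=1$. Thus $\|T_{ab}\|_q\le\|E\cdot R\|_q$.
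\end{proof}

The two local estimates combine as in \cite[Section 6]{PS}.

\begin{cl}\label{global}
For every $p\in(0,1]$ there is $C=C(m,p)$ such that $\|T\|_p^p\le\e^{C\cL}$.
\end{cl}

\begin{proof}
Construct the cells with $q:=p/2$. Define $\theta\in(0,1)$ by \eqref{holder} and put $\beta:=(1-\theta)p/2$. By \eqref{triangle}, \eqref{holder} and Propositions \ref{apriori} and \ref{HS},
\[
\|T\|_p^p\le\|T_\emptyset\|_p^p+\sum_{a,b}\|T_{ab}\|_q^{\theta p}\,\|T_{ab}\|_2^{2\beta}\le1+\e^{C\cL}\sum_{a,b}\|T_{ab}\|_2^{2\beta}\le\e^{C\cL}\,.\qedhere
\]
\end{proof}

\section{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{main}(a)]
The case $\Lambda=\emptyset$ is trivial. For $\alpha\le\frac12$ the bound follows from \eqref{defS} and Corollary \ref{global} with $p=2\alpha$. For larger $\alpha$ we use $S_\alpha\le S_{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Since $S_\alpha\ge S_\infty\ge\frac12S_2$, it suffices to treat $\alpha=2$. Let $D_1,\dots,D_n$ be the discs. The sets $A_j:=D_j\cap\Lambda$ and $B_j:=D_j\setminus\Lambda$ have area $\sigma:=\pi\varepsilon^2/2$. We call a set \emph{occupied} if it contains a particle.

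For every integer $k\ge0$ we have $1_{k\ge1}\ge k-\binom k2$. So Propositions \ref{upper corr} and \ref{lower corr} give, for all tame $G$ and sufficiently small $\varepsilon=\varepsilon(m)\le\frac18$,
\begin{align}
\PP_G(A_j\text{ occupied})&\ge\kappa\sigma-\tfrac12K^2\sigma^2\ge\tfrac12\kappa\sigma\,,\label{one}\\
\PP_G(A_j\text{ and }B_j\text{ occupied})&\le32\e\pi K^2(2\varepsilon)^2\sigma^2\le\tfrac18\kappa^2\sigma^2\,.\label{two}
\end{align}
The bound \eqref{one} also holds for $B_j$.

Let $U(X,Y)$ be the number of indices $j$ such that $X$ occupies $A_j$ and $Y$ occupies $B_j$. Moving one particle changes $U$ by at most one. We start from
\[
\e^{-S_2}=\tr(TT^*)^2\le\int\dd X\,\dd X'\,\dd Y\,\dd Y'\,\big|T(X,Y)T(X',Y')\big|\,\big|T(X,Y')T(X',Y)\big|\,.
\]
Insert $1=\e^{U(X,Y)/2}\e^{-U(X,Y)/2}$ and apply the Cauchy--Schwarz inequality. With independent configurations $Z$ and $Z'$ of law $\PP$, we obtain
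\begin{equation}\label{swap}
\e^{-2S_2}\le\E\,\e^{U(Z\cap\Lambda,\,Z\setminus\Lambda)}\cdot\E\,\e^{-U(Z\cap\Lambda,\,Z'\setminus\Lambda)}\,.
\end{equation}

For the first factor, note that $G_t:=\e^{tU(Z\cap\Lambda,Z\setminus\Lambda)}$ is tame for $t\in[0,1]$. By \eqref{two},
\[
\frac{\dd}{\dd t}\ln\E\,G_t=\sum_j\PP_{G_t}(A_j\text{ and }B_j\text{ occupied})\le\tfrac18n\kappa^2\sigma^2\,.
\]

For the second factor, let $\mathbb Q_t$ be the law of $(Z,Z')$ reweighted by $\e^{-tU(Z\cap\Lambda,Z'\setminus\Lambda)}$. Under $\mathbb Q_t$ with $t\in[0,1]$, the conditional law of either configuration given the other is of the form $\PP_G$ with $G$ tame. Using \eqref{one} once for each of them, we get
\[
-\frac{\dd}{\dd t}\ln\E\,\e^{-tU(Z\cap\Lambda,\,Z'\setminus\Lambda)}=\sum_j\mathbb Q_t(Z\text{ occupies }A_j,\ Z'\text{ occupies }B_j)\ge\tfrac14n\kappa^2\sigma^2\,.
\]
Integrating both inequalities over $t\in[0,1]$ and inserting them in \eqref{swap} yields $S_2\ge n\kappa^2\sigma^2/16$.
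\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The upper bound is Theorem \ref{main}(a). For the lower bound, choose finitely many disjoint compact arcs of $\partial\Lambda$ that avoid the corners and have total length at least $|\partial\Lambda|/2$. For large $L$, the dilated arcs contain at least $L|\partial\Lambda|/4$ points with mutual distances at least $1$. At each such point, consider the two discs of radius $\varepsilon$ centred at distance $2\varepsilon$ along the inner and the outer normal. For large $L$, one lies inside $L\Lambda$ and the other outside. Sliding one into the other, we meet a bisected disc, which stays within $3\varepsilon<\frac12$ of the point. These bisected discs are disjoint and lie in $\mathbb D_N$, so Theorem \ref{main}(b) applies.

(b) The discs $D(\mathrm ik/2,\varepsilon)$ with integer $|k|\le\sqrt N$ give the lower bound. For the upper bound, let $p\in(0,1]$, $A\ge1$ and $D:=D(0,A\sqrt N)$. Let $T^D$ be the restriction of the kernel $T$ to $X,Y\subset D$. It is also a restriction of the kernel belonging to the half-disc $\Lambda\cap D$. Hence $\|T^D\|_p^p\le\e^{CA\sqrt N}$ by Corollary \ref{global}.

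In each variable, $\Psi$ is a combination of the functions $z^k\e^{-|z|^2/2}$ with $k<mN$. By (anti)symmetry, $T$ therefore has rank at most
\[\sum_{n=0}^N\binom{mN+n}n\le(N+1)2^{(m+1)N}\,,\]
and $T-T^D$ has at most twice this rank. The functions $z^k\e^{-|z|^2/2}$ are orthogonal both on $\C$ and on $\C\setminus D$. By Markov's inequality for $\e^{|z|^2/2}$, the fraction of the squared norm of such a function outside $D$ is at most $2^{k+1}\e^{-A^2N/2}$. Thus
\[\|T-T^D\|_2^2\le N2^{mN}\e^{-A^2N/2}\,.\]
For large $A=A(m,p)$ we conclude that $\|T-T^D\|_p^p\le\operatorname{rank}(T-T^D)\,\|T-T^D\|_2^p\le1$. Now \eqref{triangle} and \eqref{defS} give the bound for $\alpha\le\frac12$, and monotonicity in $\alpha$ gives the rest.
\end{proof}

\section{The edge of the droplet and open questions}

The reason for the absence of a logarithmic enhancement can be read off from \eqref{count}. At the scale $\ell$ there are about $\cL/\ell$ squares along the boundary. Each transmits $O(\ln^2(2+\ell))$ bits across the cut, and the sum over dyadic $\ell$ converges. Nothing in this count distinguishes the edge of the droplet from its interior. So the conclusion of \cite{PS}, that a gapless edge is compatible with a strict area law, persists at fractional filling.

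The proof uses no decay of correlations. It therefore also covers large $m$, where the plasma $|\Psi|^2$ is believed to crystallize. For the same reason it cannot be expected to identify the constant term in \eqref{KP}, which is a property of the liquid.

We leave two questions open. Does $S_\alpha(L\Lambda)/L$ converge when first $N$ and then $L$ tends to infinity? And does Theorem \ref{main} hold for the Moore--Read state \cite{MR}? Its Pfaffian factor is not a product over pairs, so Lemma \ref{factor} would need a replacement.

\appendix

\section{Two facts on the lowest Landau level}

\begin{lemma}\label{mean value}
Let $g(\zeta)=P(\zeta)\e^{-|\zeta|^2/2}$, where the polynomial $P$ is divisible by $\prod_{i=1}^k(\zeta-w_i)$ and $k\ge0$. If $|z-w_i|\le\frac14$ for all $i$, then
\[
|g(z)|^2\le2\prod_{i=1}^k\big(4|z-w_i|\big)^2\int_{D(z,1)}|g|^2\,.
\]
\end{lemma}

\begin{proof}
The function
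\[F(\zeta):=P(z+\zeta)\,\e^{-\bar z\zeta-|z|^2/2}\prod_i(z+\zeta-w_i)^{-1}\]
is entire, and $|g(z)|=|F(0)|\prod_i|z-w_i|$. On the annulus $\frac12\le|\zeta|\le1$ we have $|z+\zeta-w_i|\ge\frac14$, and hence $|F(\zeta)|^2\le16^k\,\e\,|g(z+\zeta)|^2$. By subharmonicity, $|F(0)|^2$ is at most the mean of $|F|^2$ over this annulus. The annulus has area $3\pi/4$, and $4\e/(3\pi)<2$.
\end{proof}

\begin{lemma}\label{peak}
For every $z\in\mathbb D_N$ there is a function $g(\zeta)=P(\zeta)\e^{-|\zeta|^2/(2m)}$, with $P\ne0$ a polynomial of degree at most $N-1$, such that $|g(z)|\ge\frac cm\int|g|$. The constant $c>0$ is universal.
\end{lemma}

\begin{proof}
Let $n:=\lfloor(N-1)/2\rfloor$, $t:=|z|^2/(2m)$ and $g:=h^2$, where
\[
h(\zeta):=\e^{-(|\zeta|^2+|z|^2)/(4m)}\sum_{j=0}^n\frac1{j!}\Big(\frac{\zeta\bar z}{2m}\Big)^j\,.
\]
Then $h(z)=\e^{-t}\sum_{j\le n}t^j/j!$ is the probability that a Poisson variable of mean $t$ is at most $n$. Orthogonality of the monomials gives $\int|g|=2\pi m\,h(z)$. Hence $|g(z)|/\int|g|=h(z)/(2\pi m)$.

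Since $t\le N/2\le n+1$, the number $h(z)$ is at least the probability that a Poisson variable of mean $n+1$ is at most $n$. This probability is positive for every $n$ and tends to $\frac12$ by the central limit theorem. It is therefore bounded away from zero.
\end{proof}

\end{document}
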